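\documentclass[11pt,a4paper,leqno]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}{Definition}[section]
\theoremstyle{remark}
\newtheorem*{rem}{\textbf{Remark}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\ox}{\overline{x}}
\newcommand{\oy}{\overline{y}}
\newcommand{\oz}{\overline{z}}
\newcommand{\gs}{\gamma_{\Theta^s}}
\newcommand{\Hs}{\mathcal{H}^n_s}
\newcommand{\Ln}{\mathcal{L}^n}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\supp}{\operatorname{supp}}

\begin{document}
\title[Rectifiability and caloric capacity]{On rectifiability and the bilipschitz invariance of caloric capacity}
\author{Claude}
\date{Autonomous unpublished manuscript}

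\begin{abstract}
We describe in metric and geometric terms the removable sets for bounded solutions of $\partial_tf+(-\Delta_x)^sf=0$ in $\R^{n+1}$, $0<s\le 1$, the heat equation included. For $s>1/2$ we prove that the caloric capacity of a compact set is determined, up to constants, by the parabolic distances between its points, and that it is preserved, up to constants, by bilipschitz maps defined only on the set. We also prove the analogue of Vitushkin's conjecture: a compact set of finite critical Hausdorff measure is removable if and only if it is purely unrectifiable. These statements fail for every $s\le 1/2$, and in that range we characterize the removable sets of finite measure by means of graphs with a Dini condition. Finally, we describe the Ahlfors regular sets of uniformly positive capacity for $s>1/2$, and the compact semipolar sets of the heat equation.
\end{abstract}
\maketitle

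\section{Introduction}

The papers of Mateu, Prat \& Tolsa \cite{MPrTo} and Mateu \& Prat \cite{MPr} started a program to build for parabolic equations a theory of removable singularities like that of analytic capacity. The model theory has two parts. In the first, the capacity is compared with its version for positive measures \cite{To1}. The second is geometric. A compact set of finite length is removable for bounded analytic functions exactly when it is purely unrectifiable, as conjectured by Vitushkin and proved by David \cite{Da}, after Mattila, Melnikov \& Verdera \cite{MMV} had treated Ahlfors regular sets. For arbitrary compact sets, Tolsa \cite{To3} showed that removability is a bilipschitz invariant.

For bounded solutions of the equation associated with
\[
\Theta^s:=(-\Delta_x)^s+\partial_t,\qquad (x,t)\in\R^n\times\R,\quad 0<s\le1,
\]
the first part is now complete. For $s=1/2$, Hern\'andez \cite{He} compared the capacity defined by positive measures with that of a symmetric kernel, and estimated it for corner-like Cantor sets. Hern\'andez, Mateu \& Prat \cite{HeMPr} proved the semiadditivity of a symmetric variant. Recently Mart\'in-Ag\"uera \& Prat \cite{MaPr} have shown that the caloric capacity $\gs$ equals its positive version for every $s$. In particular, $\gamma_{\Theta^1}$ is the thermal capacity of Watson \cite{W}, whose null sets are the polar sets of the heat equation.

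This paper deals with the second part. The relevant distance is
\[
d_s\big((x,t),(y,u)\big):=\max\{|x-y|,|t-u|^{1/(2s)}\},
\]
and we write $\Hs$ for the associated $n$-dimensional Hausdorff measure. Sets with $\Hs(E)=0$ are removable and sets of dimension greater than $n$ are not; see Taylor \& Watson \cite{TW} for the heat equation and \cite{MPr} for the fractional setting. At the critical dimension, size does not decide the question. For $s=1/2$, a horizontal segment in the plane is not removable, while all other segments and the critical corner-like Cantor set are \cite{MPr,He}.

Our main result, Theorem \ref{thm:metric}, is a formula for the capacity that involves only the metric space $(E,d_s)$. Let $\rho_E(\ox,\oy)$ be the infimum of $\sum_i d_s(\oz_{i-1},\oz_i)^{2s}$ over the finite chains of points of $E$ that join $\ox$ to $\oy$. If $1/2<s\le1$, then for every compact set $E$,
\[
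\gs(E)\approx\sup\bigg\{\mu(E):\ \mu(B(\ox,r))\le r^n,\ \ \iint\frac{\rho_E(\ox,\oy)}{d_s(\ox,\oy)^{n+2s}}\dd\mu\dd\mu\le\mu(E)\bigg\},
\]
where $\mu$ runs over the positive measures on $E$. It follows that \emph{bilipschitz equivalent compact sets have comparable capacities} (Corollary \ref{cor:bilip}). The map need only be defined on the set, and the two sets may even be taken with different values of $s$. This cannot be read off from the heat kernel, which vanishes on pairs of simultaneous points: there are isometries that send a set of positive measure in a horizontal line to a set with no two simultaneous points.

In Section \ref{sec:finite} we obtain the analogue of David's theorem (Theorem \ref{thm:vit}): \emph{if $1/2<s\le1$ and $\Hs(E)<\infty$, then $E$ is removable if and only if it is purely $n$-unrectifiable for $d_s$}. No lower density is assumed. For $s=1$ this identifies the polar sets among the compact sets of finite critical measure. The threshold $1/2$ is sharp. For every $s\le1/2$ a removable set can be isometric to a non-removable one (Proposition \ref{prop:sharp}), so no description by distances alone exists. In that range, which contains the case of \cite{He}, Theorem \ref{thm:dini} characterizes the removable sets of finite measure through graphs that satisfy a Dini condition. Theorem \ref{thm:ur} is the counterpart of the result of \cite{MMV}. In Section \ref{sec:cont}, motivated by the work of Tolsa \cite{To2} on continuous analytic capacity, we show that a compact set is semipolar for the heat equation if and only if it is the union of a polar set and a countably rectifiable one.

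The main new ingredient is Theorem \ref{thm:main}. It extends, to all measures with bounded caloric potential, an estimate which for Lebesgue measure on a closed subset of $\R^n$ is of the type of the Marcinkiewicz integral \cite[Chapter I]{St}. Behind it is the fact that a function on a segment which is H\"older of order greater than one is constant; see \cite{Bre} for integral forms of this fact. The support of our measure may contain no segments. However, the energy identity for $\Theta^s$ shows that, at most places and scales, the measure is nearly invariant under horizontal translations. This provides chains of points of the support, and averaging over them gives a contraction from one scale to a larger one. The other steps adapt classical arguments, credited where they appear. Finite energies over cones have been related to rectifiability, in Euclidean spaces, in \cite{MO,CTo,Dab}.

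\medskip
\textit{Notation for constants}: unless otherwise stated, $C$, $c$ and the constants implicit in $\lesssim$ and $\approx$ are positive and depend only on $n$, $s$ and, when it is present, the exponent $b$. Further dependence is shown by a subscript. Measures are positive, finite and Borel, and $\|\mu\|$ is the total mass of $\mu$.

\section{Notation and preliminary results}

We write $\ox=(x,t)$, $\oy=(y,u)$, $\oz=(z,v)$ for points of $\R^{n+1}$, and identify $h\in\R^n$ with $(h,0)$. Put $|\ox|_s:=d_s(\ox,0)$, and let $B(\ox,r)$ be the closed ball for $d_s$. If $s\ge1/2$, then $d_s$ is a distance. If $s<1/2$, then $d_s^{2s}$ is a distance, so $d_s$ satisfies the triangle inequality up to a constant. The measure $\Hs$ is defined with the sums of $n$-th powers of $d_s$-diameters. For a measure $\mu$ and a Borel set $S$, its definition gives
\begin{equation}\label{eq:mass}
\mu(S)\le M\,\Hs(S)\quad\text{if }\ \mu(B(\ox,r))\le Mr^n\ \text{ for all }\ox\in S,\ r\le r_0 .
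\end{equation}
We say that $\mu$ has \emph{$n$-growth with constant $M$} if $\mu(B(\ox,r))\le Mr^n$ for all $\ox\in\supp\mu$ and $r>0$.

Let $p_t$ be the function on $\R^n$ with Fourier transform $e^{-t|\xi|^{2s}}$. The fundamental solution of $\Theta^s$ is $P(x,t):=p_t(x)$ for $t>0$, and $P(x,t):=0$ for $t\le0$. That of $\overline\Theta{}^s:=(-\Delta_x)^s-\partial_t$ is $P^*(\ox):=P(-\ox)$. Recall that $p_t(x)=t^{-n/(2s)}p_1(t^{-1/(2s)}x)$, where $p_1$ is a smooth, strictly positive probability density with $\nabla p_1\in L^1$. It is a Gaussian if $s=1$, and $p_1(x)\approx(1+|x|)^{-n-2s}$ if $s<1$ \cite{BG}. Define
\[
K(\ox):=\frac{|t|}{|\ox|_s^{n+2s}},\qquad K(0):=0,\qquad J(\mu):=\iint K(\ox-\oy)\dd\mu(\ox)\dd\mu(\oy).
\]
For $s=1/2$, $K$ is comparable to the symmetric kernel of \cite{He}. The properties of $p_1$ give
\begin{align}
&P\lesssim K\ \text{ for all }s,\qquad P+P^*\approx K\ \text{ for }s<1,\label{eq:PK}\\
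&(P+P^*)(\ox)\gtrsim_N|\ox|_s^{-n}\quad\text{if }\ 0<|\ox|_s\le N|t|^{1/(2s)}.\label{eq:cone}
\end{align}
Both $P$ and $K$ are continuous away from the origin and lower semicontinuous everywhere. Hence their potentials are lower semicontinuous.

\begin{defn}[Caloric capacity and removability]
For a compact set $E\subset\R^{n+1}$, let $\gs(E):=\sup|\langle T,1\rangle|$, over all distributions $T$ supported on $E$ with $\|P*T\|_\infty\le1$. The capacity of a Borel set is the supremum of those of its compact subsets. We call $E$ \emph{removable} if every $f\in L^\infty(\R^{n+1})$ with $\Theta^sf=0$ in $\R^{n+1}\setminus E$, in the sense of distributions, satisfies $\Theta^sf=0$ in $\R^{n+1}$.
\end{defn}

\begin{thm}[{\cite[Theorems 1.1 and 2.1, Lemma 3.1]{MaPr}; see also \cite{Ni}}]\label{thm:known}
Let $0<s\le1$ and let $E$ be compact.
\begin{enumerate}
\item The value of $\gs(E)$ does not change if $T$ is required to be a positive measure, nor if, in addition, $P$ is replaced by $P^*$.
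\item The capacity of the closed Euclidean $\delta$-neighborhood of $E$ tends to $\gs(E)$ as $\delta\to0$.
\item For every bounded open set $U$ there is a measure $\nu$ supported on $\overline U$ such that $P^**\nu\le1$ everywhere and $P^**\nu=1$ almost everywhere in $U$.
\end{enumerate}
\end{thm}

A compactly supported measure $\mu$ will be called \emph{admissible} if $\|P*\mu\|_\infty\le1$. By lower semicontinuity, $P*\mu\le1$ then holds at every point. Restrictions of admissible measures are admissible, so these measures vanish on Borel sets of zero capacity. If $A\subset\R^n$ is compact, then $\Ln|_A\times\delta_0$ is admissible, and thus
\begin{equation}\label{eq:flat}
\gs(A\times\{0\})\ge\Ln(A).
\end{equation}

The next statement is classical for $s=1$ and is proved in \cite{MPr} for $s=1/2$. We give a proof that covers all $s$.

\begin{prop}\label{prop:rem}
A compact set $E$ is removable if and only if $\gs(E)=0$.
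\end{prop}

\begin{proof}
If $\gs(E)>0$, the potential of a nonzero admissible measure on $E$ shows that $E$ is not removable. Suppose that $\gs(E)=0$, that $f\in L^\infty$, and that $T:=\Theta^sf$ is supported on $E$. Fix a test function $\varphi$, supported in a strip $\Omega=\R^n\times I$ with $I$ bounded, and let $\varepsilon>0$. Apply Theorem \ref{thm:known} to a small neighborhood of $E$ and mollify. We get $0\le g\in C_c^\infty$, supported within distance $1$ of $E$, such that $\int g\le\varepsilon$ and $w:=P^**g$ equals $1$ near $E$. Then
\[
\langle T,\varphi\rangle=\langle T,\varphi w\rangle=\int f\,\overline\Theta{}^s(\varphi w),\qquad
\overline\Theta{}^s(\varphi w)=\varphi g+w\,\overline\Theta{}^s\varphi-Q .
\]
Here $Q=2\nabla_x\varphi\cdot\nabla_xw$ if $s=1$, and otherwise
\[
Q(\ox)=c\int_{\R^n}\frac{(\varphi(\ox+h)-\varphi(\ox))(w(\ox+h)-w(\ox))}{|h|^{n+2s}}\dd h .
\]
All three terms vanish outside $\Omega$, and $\|w\|_{L^1(\Omega)}\le|I|\varepsilon$. For $0\le\theta\le1$ we have $\|p_t(\cdot+h)-p_t\|_1\lesssim|h|^\theta t^{-\theta/(2s)}$. If also $\theta<2s$, this gives
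\[
\|w(\cdot+h)-w\|_{L^1(\Omega)}\lesssim_{\theta,I,E}\varepsilon|h|^\theta .
\]
Take $\theta=1$ if $s=1$, and $\theta\in(2s-1,2s)\cap[0,1]$ otherwise. Since $|\varphi(\ox+h)-\varphi(\ox)|\lesssim_\varphi\min(1,|h|)$, we get $\|Q\|_1\lesssim_{\varphi,E}\varepsilon$. Therefore $|\langle T,\varphi\rangle|\lesssim_{\varphi,E}\varepsilon\|f\|_\infty$, and $T=0$.
\end{proof}

\section{Properties of admissible measures}

We begin with three consequences of admissibility. The last one is a form of the energy identity for $\Theta^s$.

\begin{lem}\label{lem:adm}
Let $0<s\le1$ and let $\mu$ be admissible. Then $\mu(B(\ox,r))\lesssim r^n$ for all $\ox$ and $r$. Moreover, for every $N\ge1$,
\begin{align}
\iint_{0<|\ox-\oy|_s\le N|t-u|^{1/(2s)}}\frac{\dd\mu(\ox)\dd\mu(\oy)}{|\ox-\oy|_s^n}&\lesssim_N\|\mu\|,\label{eq:coneenergy}\\
\int_{\R^{n+1}}\frac{|\xi|^{2s}}{|\xi|^{4s}+\tau^2}\,|\widehat\mu(\xi,\tau)|^2\dd\xi\dd\tau&\lesssim\|\mu\|.\label{eq:fourier}
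\end{align}
\end{lem}

\begin{proof}
By \eqref{eq:cone},
\begin{equation}\label{eq:above}
P(\oz-\oy)\gtrsim r^{-n}\quad\text{for }\ \oz=(x,t+2r^{2s})\ \text{ and }\ \oy\in B(\ox,r).
\end{equation}
This gives the growth. Estimate \eqref{eq:coneenergy} follows from \eqref{eq:cone} and $\int P*\mu\dd\mu\le\|\mu\|$.

For $\lambda>0$, the integrable kernel $P_\lambda:=e^{-\lambda t}P$ has Fourier transform $(\lambda+|\xi|^{2s}+i\tau)^{-1}$. If $g\ge0$ is a mollification of $\mu$, then $P_\lambda*g\le1$. By Plancherel's theorem, taking real parts,
\[
\int\frac{\lambda+|\xi|^{2s}}{(\lambda+|\xi|^{2s})^2+\tau^2}\,|\widehat g|^2\dd\xi\dd\tau=(2\pi)^{n+1}\int(P_\lambda*g)\,g\le(2\pi)^{n+1}\|\mu\|.
\]
Fatou's lemma yields \eqref{eq:fourier}.
\end{proof}

In the opposite direction, a potential can be estimated from information on the support. For a measure $\nu$ supported on a compact set $F$ and $0<r\le\infty$, set
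\[
\eta_\nu(r):=\sup_{\ox\in F}\int_{B(\ox,r)}K(\ox-\oy)\dd\nu(\oy),\qquad
\theta_\nu(r):=\sup_{\ox\in F,\ 0<\ell\le r}\frac{\nu(B(\ox,\ell))}{\ell^n}.
\]

\begin{lem}\label{lem:pot}
For all $\oz\in\R^{n+1}$ and $0<r\le\infty$,
\[
\int_{B(\oz,r)}P(\oz-\oy)\dd\nu(\oy)\lesssim\eta_\nu(Cr)+\theta_\nu(Cr).
\]
In particular, if $\eta_\nu(r)+\theta_\nu(r)\to0$ as $r\to0$, then $P*\nu$ is continuous.
\end{lem}

\begin{proof}
By \eqref{eq:PK} we may replace $P$ by $K$ and assume $\oz\notin F$. Let $\ox\in F$ minimize $\delta:=|\oz-\ox|_s$. For $\oy\in F$ we have $\delta\le|\oz-\oy|_s$, hence $|\ox-\oy|_s\le C|\oz-\oy|_s$. Also $|v-u|\le|t-u|+\delta^{2s}$. Therefore
\[
K(\oz-\oy)\lesssim K(\ox-\oy)+\frac{\delta^{2s}}{|\oz-\oy|_s^{n+2s}}.
\]
The first term contributes at most $\eta_\nu(Cr)$. For the second, split $\{\delta\le|\oz-\oy|_s\le r\}$ into dyadic annuli and use $\nu(B(\oz,\ell))\le\nu(B(\ox,C\ell))\lesssim\theta_\nu(Cr)\ell^n$ for $\ell\le r$.

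For the last assertion, let $\psi$ be continuous and nondecreasing, with $\psi=0$ on $[0,1]$ and $\psi=1$ on $[2,\infty)$. The kernels
\begin{equation}\label{eq:trunc}
P^{(r)}(\ox):=\psi(|\ox|_s/r)\,P(\ox)
\end{equation}
are continuous, and $P^{(r)}*\nu\to P*\nu$ uniformly as $r\to0$.
\end{proof}

\begin{cor}\label{cor:lower}
Let $\mu$ be supported on a compact set $E$. If $\mu$ has $n$-growth with constant $1$ and $J(\mu)\le\|\mu\|$, then $\gs(E)\gtrsim\|\mu\|$. If $\mu\neq0$ has $n$-growth with some constant and $J(\mu)<\infty$, then $\gs(E)>0$.
\end{cor}

\begin{proof}
The set $F:=\{\ox\in\supp\mu:K*\mu(\ox)\le2\}$ is compact, and $\mu(F)\ge\|\mu\|/2$. By Lemma \ref{lem:pot} with $r=\infty$, the measure $c\,\mu|_F$ is admissible. The second assertion follows from the first one applied to a small multiple of $\mu$.
\end{proof}

\subsection{An estimate for pseudo-distances}

Throughout this subsection, $1/2<s\le1$ and $b>1$. We fix an admissible measure $\mu$ supported on a compact set $E$, and a pseudo-distance $\rho$ on $E$ such that
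\begin{equation}\label{eq:rho}
\rho(\ox,\oy)\le|\ox-\oy|_s^b,\qquad \ox,\oy\in E.
\end{equation}
Such a $\rho$ is continuous, by the triangle inequality. We want to integrate $\rho/d_s^{\,n+b}$ against $\mu\times\mu$. The bound \eqref{eq:rho} and the growth of $\mu$ give at most $C\|\mu\|$ at each dyadic scale, and the problem is to sum over all scales.

Fix $\phi\in C_c^\infty$ with $\chi_{B(0,1)}\le\phi\le\chi_{B(0,2)}$. Put $\phi_r(x,t):=\phi(x/r,t/r^{2s})$ and $m_r:=\phi_r*\mu$. For $r>0$ and an integer $N\ge5$, define
\begin{align*}
S(r)&:=\iint_{|\ox-\oy|_s\le r}\rho(\ox,\oy)\dd\mu(\ox)\dd\mu(\oy),\\
D(r)&:=r^{2-2n-2s}\,\|\nabla_xm_r\|_{L^2(\R^{n+1})}^2,\\
V_N(r)&:=r^{-n}\,(\mu\times\mu)\big(\{|\ox-\oy|_s\le Nr,\ |t-u|>r^{2s}\}\big).
\end{align*}
Thus $D$ measures the failure of horizontal translation invariance at scale $r$, and $V_N$ counts the pairs that are far from simultaneous. Both can be summed over the scales.

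\begin{lem}\label{lem:errors}
We have
\[
\int_0^\infty\big(D(r)+V_N(r)\big)\frac{\dd r}r\lesssim_N\|\mu\|.
\]
\end{lem}

\begin{proof}
A pair is counted by $V_N(r)$ only if $|\ox-\oy|_s/N\le r<|t-u|^{1/(2s)}$. So the estimate for $V_N$ follows from Tonelli's theorem and \eqref{eq:coneenergy}.

Write $\Lambda:=|(\xi,\tau)|_s$. By Plancherel's theorem and the rapid decay of $\widehat\phi$,
\begin{align*}
\int_0^\infty D(r)\frac{\dd r}r&=c\int|\xi|^2|\widehat\mu|^2\bigg(\int_0^\infty r^{2+2s}\,|\widehat\phi(r\xi,r^{2s}\tau)|^2\frac{\dd r}r\bigg)\dd\xi\dd\tau\\
&\lesssim\int\frac{|\xi|^2}{\Lambda^{2+2s}}\,|\widehat\mu|^2\dd\xi\dd\tau .
\end{align*}
Since $|\xi|\le\Lambda$ and $s\le1$, we have $|\xi|^2\Lambda^{-2-2s}\le|\xi|^{2s}\Lambda^{-4s}$. As $\Lambda^{4s}\approx|\xi|^{4s}+\tau^2$, we conclude by \eqref{eq:fourier}.
\end{proof}

The point of the next lemma is the factor $N^{n+1}$, which is smaller than the factor $N^{n+b}$ given by scaling.

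\begin{lem}\label{lem:step}
There is a constant $C_0=C_0(n)$ such that, for all $r>0$ and all integers $N\ge5$,
\[
S(Nr)\le C_0N^{n+1}S(5r)+C_N\,r^{n+b}\big(D(r)+V_N(r)\big).
\]
\end{lem}

\begin{proof}
By \eqref{eq:rho}, the pairs with $|t-u|>r^{2s}$ contribute at most $N^br^{n+b}V_N(r)$ to $S(Nr)$. Let $S'$ be the contribution of the other pairs. They satisfy
\begin{equation}\label{eq:pairs}
|x-y|\le Nr,\qquad|t-u|\le r^{2s}.
\end{equation}
For $\oz\in\R^{n+1}$, consider the measure $\mu_{\oz}:=\phi_r(\oz-\cdot)\mu$, whose mass is $m_r(\oz)$, and set
\[
R(\oz,\oz'):=\iint\rho\dd\mu_{\oz}\dd\mu_{\oz'}.
\]

Suppose that \eqref{eq:pairs} holds. Then $\phi_r(\oz-\ox)\,\phi_r(\oz+h-\oy)=1$ whenever $|z-x|\le r$, $|z+h-y|\le r$, and $v$ is within $r^{2s}$ of both $t$ and $u$. These conditions define a set of points $(\oz,h)\in\R^{n+1}\times\R^n$ of measure at least $c(n)r^{2n+2s}$, and on it $|h|\le2Nr$. Hence
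\begin{equation}\label{eq:avg}
S'\le\frac{C(n)}{r^{2n+2s}}\int_{|h|\le2Nr}\int_{\R^{n+1}}R(\oz,\oz+h)\dd\oz\dd h .
\end{equation}

Fix $\oz$ and $|h|\le2Nr$. Put $\oz_j:=\oz+jh/(2N)$ for $0\le j\le2N$, and let $m_-$ and $m_+$ be the least and the greatest of the numbers $m_r(\oz_j)$. We distinguish two cases.

\emph{Case 1: $m_->m_+/2$.} All the masses are positive. Integrate the inequality $\rho(\ox_0,\ox_{2N})\le\sum_j\rho(\ox_{j-1},\ox_j)$ against the product of the probability measures $\mu_{\oz_j}/m_r(\oz_j)$. This gives
\[
\frac{R(\oz_0,\oz_{2N})}{m_r(\oz_0)\,m_r(\oz_{2N})}\le\sum_{j=1}^{2N}\frac{R(\oz_{j-1},\oz_j)}{m_r(\oz_{j-1})\,m_r(\oz_j)},
\]
and so $R(\oz,\oz+h)\le4\sum_jR(\oz_{j-1},\oz_j)$.

\emph{Case 2: $m_-\le m_+/2$.} Now
\[
m_+\le2(m_+-m_-)\le2|h|\int_0^1|\nabla_xm_r(\oz+\lambda h)|\dd\lambda .
\]
Points of the supports of $\mu_{\oz}$ and $\mu_{\oz+h}$ are at distance at most $(2N+4)r\le3Nr$. So $R(\oz,\oz+h)\le(3Nr)^bm_+^2$ by \eqref{eq:rho}.

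In both cases,
\begin{equation}\label{eq:both}
R(\oz,\oz+h)\le4\sum_{j=1}^{2N}R(\oz_{j-1},\oz_j)+C_N\,r^{b+2}\int_0^1|\nabla_xm_r(\oz+\lambda h)|^2\dd\lambda .
\end{equation}
Since $|\oz_j-\oz_{j-1}|_s\le r$, the integral $\int\phi_r(\oz_{j-1}-\ox)\,\phi_r(\oz_j-\oy)\dd\oz$ vanishes unless $|\ox-\oy|_s\le5r$. It never exceeds $C(n)r^{n+2s}$. Integrating \eqref{eq:both} in $\oz$, we obtain
\[
\int R(\oz,\oz+h)\dd\oz\le C(n)\,N\,r^{n+2s}S(5r)+C_N\,r^{b+2}\|\nabla_xm_r\|_2^2 .
\]
Insert this into \eqref{eq:avg}. The integration in $h$ gives a factor $C(n)(Nr)^n$, so
\[
S'\le C_0N^{n+1}S(5r)+C_N\,r^{n+b}D(r).\qedhere
\]
\end{proof}

\begin{thm}\label{thm:main}
Let $1/2<s\le1$ and $b>1$. If $\mu$ is an admissible measure supported on a compact set $E$, and $\rho$ is a pseudo-distance on $E$ that satisfies \eqref{eq:rho}, then
\[
\iint\frac{\rho(\ox,\oy)}{|\ox-\oy|_s^{n+b}}\dd\mu(\ox)\dd\mu(\oy)\lesssim\|\mu\|.
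\]
\end{thm}

\begin{proof}
For $\varepsilon>0$ put $I(\varepsilon):=\int_\varepsilon^\infty S(r)\,r^{-n-b-1}\dd r$. This is finite, because $S(r)\le r^b\|\mu\|^2$. Since $b>1$, we can fix $N=N(n,b)\ge5$ so that $C_05^{n+b}N^{1-b}\le1/2$. Multiply the inequality of Lemma \ref{lem:step} by $(Nr)^{-n-b}$ and integrate over $r>\varepsilon$ with respect to $\mathrm dr/r$. By Lemma \ref{lem:errors},
\[
I(N\varepsilon)\le\tfrac12I(5\varepsilon)+C\|\mu\|.
\]
The growth of $\mu$ gives $S(r)\lesssim r^{n+b}\|\mu\|$, so $I(5\varepsilon)\le I(N\varepsilon)+C\|\mu\|$. Therefore $I(N\varepsilon)\lesssim\|\mu\|$, uniformly in $\varepsilon$. By Tonelli's theorem, the integral in the statement equals $(n+b)\lim_{\varepsilon\to0}I(\varepsilon)$.
\end{proof}

\begin{cor}\label{cor:J}
For every $0<s\le1$, admissible measures satisfy $J(\mu)\lesssim\|\mu\|$.
\end{cor}

\begin{proof}
If $s<1$, use \eqref{eq:PK}. If $s=1$, apply Theorem \ref{thm:main} with $b=2$ and $\rho(\ox,\oy)=|t-u|$.
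\end{proof}

\section{A metric description of \texorpdfstring{$\gs$}{caloric capacity}}

We now introduce a capacity that makes sense in any compact metric space.

\begin{defn}[Chain capacity]
Let $(X,d)$ be a compact metric space and $b>1$. For $p,q\in X$ put
\[
\rho_{X,b}(p,q):=\inf\bigg\{\sum_{i=1}^kd(q_{i-1},q_i)^b:\ k\ge1,\ q_i\in X,\ q_0=p,\ q_k=q\bigg\}.
\]
The \emph{chain capacity} $\mathcal C_b(X,d)$ is the supremum of $\|\mu\|$ over the measures on $X$ that have $n$-growth with constant $1$ and satisfy
\[
\iint\frac{\rho_{X,b}(p,q)}{d(p,q)^{n+b}}\dd\mu(p)\dd\mu(q)\le\|\mu\|.
\]
\end{defn}

The function $\rho_{X,b}$ is the largest pseudo-distance on $X$ that is bounded by $d^b$. It vanishes on pairs joined by a rectifiable curve. It is comparable to $d^b$ on pairs that cannot be joined without a step comparable to their distance.

\begin{thm}\label{thm:metric}
Let $1/2<s\le1$ and $1<b\le2s$. For every compact set $E\subset\R^{n+1}$,
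\[
\gs(E)\approx\mathcal C_b(E,d_s),
\]
with constants that depend only on $n$, $s$ and $b$.
\end{thm}

\begin{proof}
Let $\mu$ be an admissible measure on $E$. By Lemma \ref{lem:adm} and Theorem \ref{thm:main} with $\rho=\rho_{E,b}$, the measure $c\mu$ competes for $\mathcal C_b(E,d_s)$. Hence $\gs(E)\lesssim\mathcal C_b(E,d_s)$, by Theorem \ref{thm:known}.

Conversely, since $b\le2s$, the function $|t-u|^{b/(2s)}$ is a pseudo-distance. It is bounded by $d_s^{\,b}$, and hence by $\rho_{E,b}$. Thus, for distinct $\ox,\oy\in E$,
\[
K(\ox-\oy)\le\bigg(\frac{|t-u|}{|\ox-\oy|_s^{2s}}\bigg)^{b/(2s)}\frac1{|\ox-\oy|_s^n}\le\frac{\rho_{E,b}(\ox,\oy)}{|\ox-\oy|_s^{n+b}}.
\]
So Corollary \ref{cor:lower} applies to every measure that competes for $\mathcal C_b(E,d_s)$.
\end{proof}

\begin{cor}\label{cor:bilip}
Let $s,s'\in(1/2,1]$ and let $E,E'\subset\R^{n+1}$ be compact. If there is an $L$-bilipschitz bijection $\Phi:(E,d_s)\to(E',d_{s'})$, then
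\[
C^{-1}\gs(E)\le\gamma_{\Theta^{s'}}(E')\le C\gs(E),\qquad C=C(n,s,s',L).
\]
In particular, $E$ is removable for $\Theta^s$ if and only if $E'$ is removable for $\Theta^{s'}$.
\end{cor}

\begin{proof}
Take $b=2\min(s,s')$. Since $\Phi$ maps chains to chains, $\rho_{E',b}(\Phi\ox,\Phi\oy)\le L^b\rho_{E,b}(\ox,\oy)$. So if $\mu$ competes for $\mathcal C_b(E,d_s)$, the image of $L^{-n-2b}\mu$ under $\Phi$ competes for $\mathcal C_b(E',d_{s'})$. The same holds for $\Phi^{-1}$. Now apply Theorem \ref{thm:metric} and Proposition \ref{prop:rem}.
\end{proof}

\begin{rem}
For $s>1/2$, a $d_s$-Lipschitz map of the whole space sends horizontal hyperplanes into horizontal hyperplanes, since its time component is H\"older of order $2s>1$ on them. The maps of Corollary \ref{cor:bilip} need not do so. Let $n=1$, let $A\subset[0,1]$ be a Cantor set of positive length with complementary intervals $I_j$, and put $f(x):=\sum_{I_j\subset[0,x]}|I_j|^{2s}$ for $x\in A$. Then $f$ is strictly increasing and $|f(x)-f(y)|\le|x-y|^{2s}$. Thus $(x,0)\mapsto(x,f(x))$ is an isometry. Its image is not removable, although it meets each horizontal line at most once.
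\end{rem}

\section{Removable sets of finite \texorpdfstring{$\Hs$}{critical} measure}\label{sec:finite}

\begin{defn}[$s$-graphs and Dini graphs]
Let $0<s\le1$. An \emph{$s$-graph} is a set $G=\{(x,f(x)):x\in A\}$, where $A\subset\R^n$ is compact and $|f(x)-f(y)|\le|x-y|^{2s}$ on $A$. It is a \emph{Dini graph} if, in addition,
\begin{equation}\label{eq:dini}
\int_A\int_A\frac{|f(x)-f(y)|}{|x-y|^{n+2s}}\dd x\dd y<\infty .
\end{equation}
\end{defn}

The projection of $(G,d_s)$ onto $A$ is an isometry, so it carries $\Hs|_G$ to a constant multiple of $\Ln|_A$. The integrand in \eqref{eq:dini} is $K(\ox-\oy)$, where $\ox,\oy$ are the points of $G$ over $x,y$. Hence \eqref{eq:dini} says that $J(\Hs|_G)<\infty$. Compact subsets of Dini graphs are Dini graphs.

To find graphs inside a set we adapt the cone argument of Besicovitch and Federer; see \cite[Lemma 15.14]{Ma1}, and \cite{Ma2} for the parabolic setting.

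\begin{lem}\label{lem:graph}
Let $\nu$ be a measure supported on a compact set $F$, and let $B$ be a ball of radius $r$. There is an $s$-graph $G\subset F\cap B$, possibly empty, such that
\[
\nu(B\setminus G)\lesssim\eta_\nu(Cr)\,r^n .
\]
\end{lem}

\begin{proof}
For $\ox\in F\cap B$ let
\[
\ell(\ox):=\max\big\{|t-u|^{1/(2s)}:\ \oy\in F\cap B,\ |x-y|\le|t-u|^{1/(2s)}\big\}\le Cr .
\]
Any two points of $\{\ell=0\}$ satisfy $|t-u|\le|x-y|^{2s}$. So the closure $G$ of this set is an $s$-graph.

Suppose that $\ell:=\ell(\ox)>0$, and let $\oy$ attain the maximum. Let $\oz\in F\cap B$ with $|z-x|\le\ell$. By maximality, $|v-t|\le\ell^{2s}$. Hence $\oz$ is within distance $C\ell$ of both $\ox$ and $\oy$. Since $|t-u|=\ell^{2s}$, one of $|v-t|$, $|v-u|$ is at least $\ell^{2s}/2$. Therefore $K(\oz-\ox)+K(\oz-\oy)\gtrsim\ell^{-n}$, and integration in $\oz$ gives
\begin{equation}\label{eq:cyl}
\nu\big(\{\oz\in B:|z-x|\le\ell(\ox)\}\big)\lesssim\eta_\nu(Cr)\,\ell(\ox)^n .
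\end{equation}
Apply the $5r$-covering theorem to the balls of $\R^n$ with center $x$ and radius $\ell(\ox)/5>0$. We get points $\ox_i$ whose cylinders in \eqref{eq:cyl} cover $\{\ell>0\}$. The selected balls are disjoint and lie in a ball of radius $Cr$, so $\sum_i\ell(\ox_i)^n\lesssim r^n$. Summing \eqref{eq:cyl} over $i$ proves the lemma.
\end{proof}

\begin{lem}\label{lem:find}
Let $\mu$ be admissible, and let $S$ be a Borel set of $\sigma$-finite $\Hs$ measure with $\mu(S)>0$. Then $S$ contains a Dini graph of positive $\Hs$ measure.
\end{lem}

\begin{proof}
By Corollary \ref{cor:J}, $K*\mu<\infty$ $\mu$-almost everywhere. By Egorov's theorem there is a compact set $F\subset S$, with $\Hs(F)<\infty$ and $\mu(F)>0$, such that $\nu:=\mu|_F$ satisfies $\eta_\nu(r)\to0$ as $r\to0$. On the other hand, $\theta_\nu(r)$ does not tend to $0$, since otherwise \eqref{eq:mass} would give $\nu(F)=0$. So there are $\kappa>0$ and balls $B_k$ of radii $r_k\to0$ with $\nu(B_k)\ge\kappa r_k^n$. For large $k$, Lemma \ref{lem:graph} gives an $s$-graph $G\subset F$ with $\mu(G)>0$.

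The projection of $\mu|_G$ to $\R^n$ has $n$-growth, so it has a density with respect to $\Ln$. Choose a compact subset $A$ of the projection of $G$, with $\Ln(A)>0$, on which this density is at least some $\delta>0$. For the part of $G$ over $A$, the integral \eqref{eq:dini} is at most $\delta^{-2}J(\mu)<\infty$.
\end{proof}

\begin{thm}\label{thm:dini}
Let $0<s\le1$, and let $E$ be a compact set of finite or $\sigma$-finite $\Hs$ measure. Then $E$ is removable if and only if $\Hs(E\cap G)=0$ for every Dini graph $G$.
\end{thm}

\begin{proof}
If $\Hs(E\cap G)>0$, Corollary \ref{cor:lower} applied to $\Hs|_{E\cap G}$ gives $\gs(E)>0$. If $\gs(E)>0$, apply Lemma \ref{lem:find} to a nonzero admissible measure on $E$. We conclude by Proposition \ref{prop:rem}.
\end{proof}

For $s>1/2$ the Dini condition disappears. We use the usual notion of rectifiability in a metric space: $E$ is \emph{purely $n$-unrectifiable} if $\Hs(E\cap g(A))=0$ for every $A\subset\R^n$ and every Lipschitz map $g:A\to(\R^{n+1},d_s)$. We also need a theorem of Kirchheim \cite{Ki}; see also \cite[Lemma 4.1]{AK}. It implies that if a Lipschitz image of a closed subset of $\R^n$ in a metric space has positive $n$-dimensional measure, then it contains a bilipschitz image of a compact subset of $\R^n$ of positive measure.

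\begin{thm}\label{thm:vit}
Let $1/2<s\le1$, and let $E$ be a compact set of finite or $\sigma$-finite $\Hs$ measure. The following are equivalent:
\begin{enumerate}
\item $E$ is removable for bounded solutions of the $\Theta^s$-equation.
\item $E$ is purely $n$-unrectifiable.
\item $\Hs(E\cap G)=0$ for every $s$-graph $G$.
\end{enumerate}
\end{thm}

\begin{proof}
Suppose that $\Hs(E\cap g(A))>0$ for a Lipschitz map $g$. Extend $g$ to $\overline A$ and restrict it to the closed set $g^{-1}(E)$. By Kirchheim's theorem, $E$ contains a bilipschitz image of $A'\times\{0\}$, where $A'$ is compact and $\Ln(A')>0$. By \eqref{eq:flat} and Corollary \ref{cor:bilip}, $\gs(E)>0$. So (1) implies (2). Every $s$-graph is a Lipschitz image of a subset of $\R^n$, so (2) implies (3). Finally, (3) implies (1) by Theorem \ref{thm:dini}.
\end{proof}

\subsection{The range \texorpdfstring{$s\le1/2$}{s at most 1/2}}

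The next example shows that Corollary \ref{cor:bilip} and Theorem \ref{thm:vit} fail for each $s\le1/2$.

\begin{prop}\label{prop:sharp}
If $0<s\le1/2$, there is a removable $s$-graph over $[0,1]^n$. It is isometric, for $d_s$, to the non-removable set $[0,1]^n\times\{0\}$.
\end{prop}

\begin{proof}
We first find $f:\R^n\to\R$ with $|f(x)-f(y)|\le|x-y|^{2s}$ and
\begin{equation}\label{eq:osc}
\sup_{|y-x|\le r}|f(y)-f(x)|\ge c\,r^{2s}\qquad\text{for all }x\in\R^n,\ 0<r<1 .
\end{equation}
If $s=1/2$, take $f(x)=x_1$. If $s<1/2$, take a small multiple of $w(x_1)$, where $w(\lambda):=\sum_{k\ge0}2^{-2sk}\cos(2^k\lambda)$ is the Weierstrass function, which is H\"older of order $2s$. To check the classical bound \eqref{eq:osc}, let $\psi$ be a Schwartz function with $\widehat\psi$ supported in $(1/2,2)$ and $\widehat\psi(1)=1$. Then
\[
\bigg|\int_\R\big(w(\lambda-2^{-k}h)-w(\lambda)\big)\psi(h)\dd h\bigg|=\tfrac12\,2^{-2sk}.
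\]
By the H\"older bound, the region $|h|>C$ contributes at most half of this if $C$ is large. This gives \eqref{eq:osc}.

By \eqref{eq:osc} and the H\"older bound, $|f(y)-f(x)|\gtrsim r^{2s}$ for all $y$ in some ball of radius $c'r$ contained in $\{|y-x|\le2r\}$. So, if $x$ is a density point of a set $A$,
\[
\int_{A\cap\{|y-x|\le2r\}}\frac{|f(x)-f(y)|}{|x-y|^{n+2s}}\dd y\gtrsim1\quad\text{for all small }r,
\]
and the integral over $A$ diverges. Thus \eqref{eq:dini} fails whenever $\Ln(A)>0$. By Theorem \ref{thm:dini}, the graph of $f$ over $[0,1]^n$ is removable.
\end{proof}

For $s=1/2$ and subsets of smooth hypersurfaces, Theorem \ref{thm:dini} takes a simple form. It extends the results on segments in \cite{MPr,He}.

\begin{cor}
Let $E$ be a compact subset of a hypersurface $\Gamma\subset\R^{n+1}$ of class $C^{1,\alpha}$, $\alpha>0$. Then $E$ is removable for $\Theta^{1/2}$ if and only if the points of $E$ where $\Gamma$ has a horizontal tangent hyperplane form a set of zero surface measure.
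\end{cor}

\begin{proof}
Near a point with horizontal tangent, $\Gamma$ is the graph of a function $f\in C^{1,\alpha}$. On the critical set of $f$ we have $|f(x)-f(y)|\lesssim_f|x-y|^{1+\alpha}$. So the graph over any small compact part of this set is a Dini graph, and the condition is necessary.

Conversely, suppose that $E$ contains the Dini graph of some $f$ over a set $A$ of positive measure. Extend $f$ to a Lipschitz function on $\R^n$. At a density point of $A$ where $f$ has a nonzero differential, the inner integral in \eqref{eq:dini} diverges. By Rademacher's theorem, almost every $x\in A$ is therefore a density point with $\nabla f(x)=0$. Over such a point, every horizontal direction is a limit of secant directions of $\Gamma$, so the tangent hyperplane is horizontal.
\end{proof}

\subsection{Ahlfors regular sets}

A closed set $E$ is \emph{$n$-Ahlfors regular} if $\Hs(E\cap B(\ox,r))$ is comparable to $r^n$ for all $\ox\in E$ and $0<r<\operatorname{diam}E$. For these sets Theorem \ref{thm:vit} has a quantitative version. The last step of its proof is a random form of the coding argument of Jones \cite{Jo}; compare also \cite{MO}.

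\begin{thm}\label{thm:ur}
Let $1/2<s\le1$ and let $E$ be $n$-Ahlfors regular. The following are equivalent, where $B$ runs over the balls centered on $E$ of radius $r<\operatorname{diam}E$:
\begin{enumerate}
\item There is $c_1>0$ such that $\gs(E\cap B)\ge c_1r^n$ for every $B$.
\item There is $c_2>0$ such that every $E\cap B$ contains an $s$-graph $G$ with $\Hs(G)\ge c_2r^n$.
\item There are $c_3,L>0$ such that every $E\cap B$ contains an $L$-bilipschitz image of a compact set $A\subset\R^n$ with $\Ln(A)\ge c_3r^n$.
\end{enumerate}
\end{thm}

\begin{proof}
Clearly (2) implies (3), and (3) implies (1) by \eqref{eq:flat} and Corollary \ref{cor:bilip}. Assume (1). In this proof, constants may depend on $c_1$ and on the regularity constant of $E$.

Take an admissible measure $\mu$ on $E\cap B$ with $\|\mu\|\gtrsim r^n$. Let $Z$ be the set of $\ox\in E\cap B$ such that $\mu(B(\ox,5\ell))<\delta\ell^n$ for some $\ell\le r$. The $5r$-covering theorem and the regularity of $E$ give $\mu(Z)\lesssim\delta r^n$. Fix $\delta$ so that $\mu(Z)\le\|\mu\|/4$. By Corollary \ref{cor:J}, there is a compact set $F\subset(E\cap B)\setminus Z$ with $\mu(F)\gtrsim r^n$ on which $K*\mu\le C$.

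For $j\in\mathbb Z$, say that two points of $F$ form a \emph{$j$-pair} if
\[
|x-y|\le2^{-j},\qquad 2^{-j-1}\le|t-u|^{1/(2s)}\le2^{-j}.
\]
Let $F_j$ be the compact set of points that belong to some $j$-pair. If $\ox,\oy$ is a $j$-pair, then $B(\oy,2^{-j-2})$ has $\mu$-measure at least $c2^{-jn}$. On this ball, $K(\ox-\cdot)\gtrsim2^{jn}$ and $2^{-j-2}\le|\ox-\cdot|_s\le2^{-j+1}$. Since $K*\mu(\ox)\le C$, each $\ox\in F$ lies in at most $M$ of the sets $F_j$, for a constant $M$.

For each $j$, divide the time axis into half-open intervals of length $2^{-2s(j+1)}$ and color them periodically with five colors. Since $2^{2s}\le4$, the two times of a $j$-pair get different colors. Choose one color for each $j$, independently and uniformly at random. Let $G_0$ be the set of $\ox\in F$ such that, whenever $\ox\in F_j$, the time $t$ has the color chosen for $j$. Each point of $F$ belongs to $G_0$ with probability at least $5^{-M}$. So $\mu(G_0)\ge5^{-M}\mu(F)$ for some choice.

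The set $G_0$ contains no $j$-pair for any $j$, so its points satisfy $|t-u|\le|x-y|^{2s}$. Its closure $G\subset F$ is an $s$-graph, and $\Hs(G)\gtrsim\mu(G)\gtrsim r^n$ by \eqref{eq:mass}.
\end{proof}

\section{The continuous variant of \texorpdfstring{$\gs$}{caloric capacity}}\label{sec:cont}

\begin{defn}[Continuous caloric capacity]
For a compact set $E$, let $\alpha_{\Theta^s,+}(E)$ be the supremum of $\|\mu\|$ over the admissible measures on $E$ for which $P*\mu$ is continuous on $\R^{n+1}$.
\end{defn}

For $s=1$ it is known that $\alpha_{\Theta^1,+}(E)=0$ if and only if $E$ is semipolar; see \cite[Chapter VI]{BH} and \cite{Brz}. We use this fact only to interpret the next theorem. The last part of the proof follows the splitting argument in Dellacherie's theory of thin sets \cite{De}.

\begin{thm}
Let $0<s\le1$ and let $E$ be compact. The following are equivalent:
\begin{enumerate}
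\item $\alpha_{\Theta^s,+}(E)=0$.
\item $E$ is the union of a Borel set of zero $\gs$ capacity and countably many Dini graphs.
\item $E$ is the union of a Borel set of zero $\gs$ capacity and a set of $\sigma$-finite $\Hs$ measure.
\end{enumerate}
\end{thm}

\begin{proof}
It is clear that (2) implies (3). Assume (3), and let $\mu$ be an admissible measure on $E$ with continuous potential. The continuous functions $P^{(r)}*\mu$, with $P^{(r)}$ as in \eqref{eq:trunc}, increase to $P*\mu$ as $r\downarrow0$. By Dini's theorem the convergence is locally uniform. Together with \eqref{eq:above}, this gives $\theta_\mu(r)\to0$. By \eqref{eq:mass}, $\mu$ vanishes on sets of $\sigma$-finite measure. It also vanishes on sets of zero capacity, so $\mu=0$ and (1) holds.

Now assume (1). We claim that every compact set $F\subset E$ with $\gs(F)>0$ contains a Dini graph of positive measure. Let $\mu\ne0$ be admissible on $F$, and put
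\[
S:=\Big\{\ox\in F:\ \limsup_{r\to0}\,r^{-n}\mu(B(\ox,r))>0\Big\}.
\]
By the $5r$-covering theorem, $S$ has $\sigma$-finite $\Hs$ measure. Suppose that $\mu(S)=0$. Then Corollary \ref{cor:J} and Egorov's theorem give a nonzero restriction $\nu$ of $\mu$ to a compact set with $\eta_\nu(r)+\theta_\nu(r)\to0$. By Lemma \ref{lem:pot} its potential is continuous, contrary to (1). So $\mu(S)>0$, and the claim follows from Lemma \ref{lem:find}.

Let $\mathcal G$ be a maximal family of pairwise disjoint Dini graphs of positive measure contained in $E$. If $\mathcal G$ is countable, the rest of $E$ is a Borel set, and it has zero capacity by the claim. This is (2).

Suppose that $\mathcal G$ is uncountable. Its members have positive capacity, by Corollary \ref{cor:lower}. Passing to an uncountable subfamily, we may assume that each $G\in\mathcal G$ carries a probability measure $\mu_G$ with $P*\mu_G\le M$, for a fixed $M$. The compact subsets of $E$ form a separable space for the Euclidean Hausdorff distance. After discarding countably many members, we may thus assume that $\mathcal G$ has no isolated points. Then every open set that contains a member of $\mathcal G$ contains two of them.

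By induction, we choose for each finite binary word $w$ a graph $G_w\in\mathcal G$ and a compact neighborhood $U_w$ of $G_w$, so that $U_{w0}$ and $U_{w1}$ are disjoint subsets of $U_w$. Let $\nu$ be a weak limit of a subsequence of the measures $2^{-j}\sum_{|w|=j}\mu_{G_w}$. It is a probability measure on $E$. Fix $k$, group the terms by the first $k$ letters of $w$, and pass to a further subsequence. We obtain
\[
\nu=2^{-k}\sum_{|w|=k}\nu_w,
\]
where $\nu_w$ is a probability measure on $U_w$. By the lower semicontinuity of $P$, we have $P*\nu_w\le M$. The function $P*\nu_w$ is continuous outside $U_w$, and each point lies in at most one $U_w$ with $|w|=k$. So the oscillation of $P*\nu$ at any point is at most $2^{-k}M$. As $k$ is arbitrary, $P*\nu$ is continuous. Then $\alpha_{\Theta^s,+}(E)\ge1/M$, which contradicts (1).
\end{proof}

\end{document}
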